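\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Wit}{Wit}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1.}}

\begin{document}

\title{Spectral hypergraph sparsifiers of linear size}
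\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every weighted hypergraph on $n$ vertices has a spectral $\e$-sparsifier with $O(n/\e^2)$ hyperedges, whatever its rank $D$. This is optimal up to a constant factor, and extends the graph theorem of Batson, Spielman, and Srivastava to hypergraphs. It improves the bound $O(\e^{-2} n \log n \log D)$ of Lee and of Jambulapati, Liu, and Sidford (2022), and the bound $O(\e^{-2} n \log n)$ of Liu and Zhang (2026).
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $H=(V,E,w)$ be a hypergraph with $n$ vertices, positive weights, and at least two vertices in each hyperedge. The energy of a vector $x \in \R^V$ is
\[
   Q_H(x) := \sum_{e \in E} w_e Q_e(x), \qquad Q_e(x) := \max_{u,v \in e}\, (x_u-x_v)^2 .
\]
For a graph this is the Laplacian quadratic form, and for the indicator of a set it is the weight of the corresponding cut. A {\em spectral $\e$-sparsifier} of $H$ is a weighted hypergraph $\tilde H=(V,\tilde E,\tilde w)$ with $\tilde E \subseteq E$ and
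\[
   |Q_{\tilde H}(x)-Q_H(x)| \le \e\, Q_H(x) \qquad \text{for all } x \in \R^V .
\]
The definition is due to Spielman and Teng \cite{ST11} for graphs and to Soma and Yoshida \cite{SY19} in general.

Graphs have sparsifiers with $O(n/\e^2)$ edges \cite{BSS12}. For hypergraphs of rank $D := \max_e |e|$, the bound $O(n^3/\e^2)$ of \cite{SY19} was followed by $O(\e^{-2} D^3 n \log n)$ \cite{BST19}, by $nD(\e^{-1}\log n)^{O(1)}$ \cite{KKTY21a}, and by $O(\e^{-4} n \log^3 n)$ \cite{KKTY21b}. Lee \cite{Lee23} and, independently, Jambulapati, Liu, and Sidford \cite{JLS23} used generic chaining to reach $O(\e^{-2} n \log n \log D)$. A recent preprint of Liu and Zhang \cite{LZ26} states the bound $O(\e^{-2} n \log n)$ and leaves open whether $O(n/\e^2)$ is possible. We show that it is.

\begin{theorem}\label{thm:main}
For every $\e \in (0,1)$, every weighted hypergraph on $n$ vertices has a spectral $\e$-sparsifier with
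\[
   |\tilde E| \le O\!\left(\frac{n}{\e^2}\right).
\]
\end{theorem}

For $\e > 1/\sqrt n$, there are graphs that need $\Omega(n/\e^2)$ edges just to preserve their cuts \cite{ACKQWZ16}, so the bound is optimal. Theorem~\ref{thm:main} also improves the $O(\e^{-2} n \log n)$ bound of \cite{CKN20} for hypergraph cut sparsifiers. Through the reduction of \cite{KPS24}, which turns a directed hypergraph into an undirected one on $n^2+1$ vertices, it gives spectral sparsifiers of size $O(n^2/\e^2)$ for directed hypergraphs.

The proof does not use any of the earlier sparsification theorems. It establishes existence only: we do not obtain a polynomial-time algorithm, and we make no attempt to optimize constants. Some use of the combinatorial structure of $Q_H$ is necessary. In Section~\ref{sec:norms} we show that general sums of squares of $\ell_\infty$-type seminorms on $\R^n$, the setting of the chaining estimates in \cite{Lee23,JLS23}, can require $\Omega(n \log n)$ terms.

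\subsection{Partial coloring and the sketching of a Poisson process}

Independent sampling loses a logarithm already for the complete graph. We instead delete hyperedges in rounds, following the discrepancy approach of Reis and Rothvoss \cite{RR20}, which has recently produced linear-size sparsifiers for $\ell_1$ norms \cite{RR26} and for binary linear codes \cite{BKMT26}. In each round we find $s \in [-1,1]^E$ with a constant fraction of its coordinates equal to $-1$ and
\[
   \Big|\sum_{e \in E} s_e w_e Q_e(x)\Big| \le O\big(\sqrt{n/|E|}\big)\, Q_H(x) \qquad \text{for all } x,
\]
and we replace $w_e$ by $(1+s_e)w_e$.

\paragraph{Flat measures}
By convex duality, an obstruction to finding $s$ consists of mixtures of test vectors. Because we may ignore a small fraction of the hyperedges, we can assume that no hyperedge receives much more than its share of the energy of a mixture. Call a finitely supported nonnegative measure $\mu$ on $\R^V$ {\em flat} for $H$ if
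\[
   \int w_e Q_e \, d\mu \le 1 \qquad \text{for every } e \in E .
\]
Our main estimate limits how well flat measures can correlate with random signs.

\begin{theorem}\label{thm:flat}
There is a set $E^* \subseteq E$ with $|E^*| \ge |E|/2$ and the following property. If $\sigma \in \{-1,1\}^E$ is uniformly random and $\sigma \mapsto \mu_\sigma$ is any assignment of flat measures, then
\[
   \sum_{e \in E^*} \left| \E\Big[\sigma_e \int w_e Q_e \, d\mu_\sigma\Big] \right| \le O\big(\sqrt{n|E|}\big).
\]
\end{theorem}

\paragraph{A self-similar process}
The right-hand side is the correlation that one could achieve from $O(n)$ bits of information about $\sigma$. So it suffices to find an unbiased estimator of the energies that has bounded variance and can be computed from $O(n)$ bits. We sample dilated copies of the test vectors, called {\em jumps}, from a Poisson process $X$. The intensity is chosen so that the union of four independent copies of $X$, shrunk by a factor of two, has the law of $X$. We then sketch $X$ in $O(n)$ bits, well enough to recover a truncated energy of each hyperedge with {\em constant} mean square error on average. When the four copies are compared with their shrunken union, the biases of the sketches cancel exactly. There is therefore no sum over levels of precision, and no logarithmic loss in $\e$.

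\paragraph{Links and names}
After discarding half of the hyperedges, we can write each difference $x_u-x_v$ as a sum of local increments, which we call {\em links}. There are $O(n)$ links, and a typical one sees $O(1)$ significant jumps. The sketch stores the increments of those jumps. It cannot afford to say which increments belong to the same jump, so we give each jump a random name and store only a prefix, typically of constant length. Most of the work goes into showing that the resulting ambiguity is harmless, even for large hyperedges and for jumps of very different sizes.

\subsection{Notation}

We write $A \lesssim B$ when $A \le CB$ for an absolute constant $C$. Logarithms are in base two, $\|\cdot\|$ is the Euclidean norm, and $\Ent$ is Shannon entropy. We put
\[
   x(u,v) := x_u-x_v, \qquad N_e(x) := \max_{u,v \in e} x(u,v) = \sqrt{Q_e(x)}, \qquad L_l := 2^{2^l} \quad (l \ge 0).
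\]

\section{Correlation with random signs}\label{sec:corr}

\subsection{Hierarchies}

In this section $F$ is a set of unweighted hyperedges equipped with the following structure, which we construct in Section~\ref{sec:hierarchy}.

\begin{definition}\label{def:hierarchy}
A {\em hierarchy of size $d$} for $F$ consists of successively coarser partitions $\cP_0,\cP_1,\ldots$ of a subset of $V$ containing all hyperedges of $F$, and a finite set of {\em links}. A link $a$ has a level $l(a) \ge 0$, a nonempty set $V_a$ contained in a part of $\cP_{l(a)}$, a linear map $c_a : \R^V \to \R^{V_a}$, and a seminorm $|x|_a \ge \|c_a x\|_\infty$. We abbreviate $L_a := L_{l(a)}$ and require:
\begin{enumerate}[label=(H\arabic*)]
\item There are $O(d L_l^{-26})$ links of level $l$, and their sets $V_a$ are disjoint.
\item A part of $\cP_l$ contains $V_a$ for at most $L_l^{O(1)}$ links of level at most $l$.
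\item If $u,v \in e \in F$, then $x(u,v) = \sum_{a :\, u \in V_a} (c_a x)_u - \sum_{a :\, v \in V_a} (c_a x)_v$.
\item For $0<\eta \le 1/2$, the set $\{c_a x : |x|_a \le 1\}$ has an $\eta$-net in $\ell_\infty$ of size $2^{O(\eta^{-1}\log(1/\eta))}$.
\end{enumerate}
A finitely supported nonnegative measure $\mu$ is {\em admissible} if $\int Q_e\,d\mu \le 1$ for all $e \in F$ and $\int |x|_a^2\,d\mu \lesssim L_a^2$ for all links $a$.
\end{definition}

Let $\cA(u,v)$ be the set of links $a$ for which $V_a$ contains $u$ or $v$. It has at most two links of each level. Hence for $k \ge 2$,
\begin{equation}\label{eq:path}
   \#\{a \in \cA(u,v) : L_a \le k\} \le 2+2\log\log k, \qquad
   \sum_{a \in \cA(u,v)} \max(k,L_a)^{-3} \lesssim k^{-2}.
\end{equation}

The rest of the section proves the next theorem.

\begin{theorem}\label{thm:corr}
Suppose that $F \subseteq E$ has a hierarchy of size $d$. If $\sigma \in \{-1,1\}^E$ is uniformly random and every $\mu_\sigma$ is admissible, then
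\[
   \sum_{e \in F} \left|\E\Big[\sigma_e \int Q_e\,d\mu_\sigma\Big]\right| \lesssim \sqrt{d|F|}.
\]
\end{theorem}

\subsection{A self-similar Poisson process}

We may assume that $\mu_\sigma$ has no mass at $0$. Define a measure $\nu_\sigma$ by
\[
   \int f\,d\nu_\sigma := \sum_{t \in \Z} 4^{-t} \int f(2^t x)\,d\mu_\sigma(x).
\]
If $R \ge 0$ is positively homogeneous of degree one, then summing a geometric series gives
\begin{equation}\label{eq:tail}
   \nu_\sigma\{R \ge s\} \le 2 s^{-2} \int R^2\,d\mu_\sigma \qquad (s>0).
\end{equation}

A {\em name} is a pair of infinite bit strings. Given $\sigma$, let $X$ be a Poisson process whose intensity $\pi$ is the product of $\nu_\sigma$ and the uniform distribution on names. Its points are the {\em jumps}. We write $x^j$ for the vector of a jump $j$, and $N_e(j)$, $Q_e(j)$, and so on for the values of functions at $x^j$. Write $i \sim_k j$ if the names of $i$ and $j$ agree in the first $k$ bits of both strings. The equivalence classes of names under $\sim_k$ are the {\em $k$-classes}. We will use the Mecke formula \cite[Thm.~4.1]{LP17}: for $f \ge 0$, conditionally on $\sigma$,
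\begin{equation}\label{eq:mecke}
   \E \sum_{j \in X} f(j,X) = \int \E f(j, X \cup \{j\})\,d\pi(j).
\end{equation}

For each $l$, we also {\em mark} each part of $\cP_l$ with probability $L_l^{-26}$, independently of everything else. A {\em sample} consists of $\sigma$, $X$, and the marks. Its vector of truncated energies is
\[
   Y_e := \sum_{j \in X} (Q_e(j)-1)_+ , \qquad e \in F.
\]
By \eqref{eq:tail}, this sum almost surely has finitely many nonzero terms.

\begin{lemma}[Sketching]\label{lem:sketch}
There is a countably valued function $W$ of the sample with $\Ent(W) \lesssim d$ and the following property. If two samples have the same $W$ and are drawn conditionally independently given $W$, then their truncated energies satisfy $\E\|Y-Y'\|^2 \lesssim |F|$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
By Lemma~\ref{lem:sketch}, $Y$ has a finite second moment conditionally on each value of $W$, and $\Phi(W) := \E[Y \mid W]$ satisfies $\E\|Y-\Phi(W)\|^2 \lesssim |F|$.

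Given $\sigma$, take independent copies $X^1,\ldots,X^4$ of $X$. Let $X^0$ be their union with every vector divided by two. The image of $4\nu_\sigma$ under $x \mapsto x/2$ is $\nu_\sigma$, so $X^0$ also has the conditional law of $X$. Add independent marks to the five processes, and let $Y^r,W^r$ be the associated variables. Set
\[
   Z := \sum_{r=1}^4 Y^r - 4Y^0, \qquad \Psi := \sum_{r=1}^4 \Phi(W^r) - 4\Phi(W^0).
\]
The five errors $Y^r-\Phi(W^r)$ have the same law given $\sigma$. Therefore
\[
   \E[\Psi \mid \sigma] = \E[Z \mid \sigma], \qquad \E\|\Psi-Z\|^2 \lesssim |F|.
\]
Now $Z_e$ is the sum of $\psi(Q_e(j))$ over the jumps of $X^1,\ldots,X^4$, where $\psi(q) := (q-1)_+-(q-4)_+ \in [0,3]$. For $q \ge 0$,
\[
   \sum_{t \in \Z} 4^{-t}\psi(4^t q) = \sum_{t \in \Z} \big((q-4^{-t})_+-(q-4^{1-t})_+\big) = q .
\]
Given $\sigma$, the Poisson sum $Z_e$ thus has mean $4\int Q_e\,d\mu_\sigma \le 4$ and variance at most $12$. In particular, $\E\|\Psi\|^2 \lesssim |F|$.

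We finish with the standard information bound for random access codes (cf.\ \cite{ANTV02}). Let $\bar W := (W^0,\ldots,W^4)$ and $\hat\sigma_e := \E[\sigma_e \mid \bar W]$ for $e \in F$. Pinsker's inequality and the independence of the signs give
\[
   \E\|\hat\sigma\|^2 \lesssim \sum_{e \in F} \big(\Ent(\sigma_e)-\Ent(\sigma_e \mid \bar W)\big) \le \Ent(\bar W) \lesssim d .
\]
Since $\Psi$ is a function of $\bar W$, Cauchy--Schwarz yields
\[
   4\sum_{e \in F}\left|\E\Big[\sigma_e \int Q_e\,d\mu_\sigma\Big]\right|
   = \sum_{e \in F} \big|\E[\hat\sigma_e \Psi_e]\big| \lesssim \sqrt{d|F|}. \qedhere
\]
\end{proof}

\subsection{The sketch}\label{sec:sketch}

Fix a sufficiently large absolute integer $k_0$; in particular, $k^{-4} > 2^{-k/10}$ for $k \ge k_0$. The letter $k$ always denotes an integer. In this subsection, expectations and probabilities are conditional on $\sigma$, and the bounds are uniform in $\sigma$.

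\paragraph{Separation on a hyperedge}
Let $\Lambda_e$ be the least number of the form $L_l \ge k_0$ such that for every $k \ge \Lambda_e$:
\begin{enumerate}[label=(S)]
\item At most $k^{12}$ jumps have $N_e(j) \ge k^{-4}$, and the {\em first} strings in their names have distinct prefixes of length $k$.
\end{enumerate}
The number of these jumps is Poisson with mean at most $2k^8$. So (S) fails at $k$ with probability $2^{-\Omega(k)}$. Rounding up to the next $L_l$ at most squares a number, so each moment of $\Lambda_e$ is bounded by a constant. This remains true if we add one jump with $N_e \ge 1$ and an independent uniform name.

For $j \in X$, let $\Lambda_{e,j}$ be the value that $\Lambda_e$ takes if $N_e(j)$ is replaced by $1$. It does not depend on $x^j$, and it equals $\Lambda_e$ when $N_e(j) \ge 1$.

\paragraph{Witnesses and kernels}
The {\em witness pair} of $(e,x)$ is the first pair $u,v \in e$, in a fixed order, with $x(u,v)=N_e(x)$. Put $\Wit(e,x) := \cA(u,v)$. This set is unchanged by positive scaling of $x$.

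We also need to keep track of the places where the {\em other} jumps take extreme values on $e$. Fix $(e,j)$ and write $K = \Lambda_{e,j} = L_l$. A vertex of $e$ is {\em sharp} if it lies in a marked part of $\cP_l$. A vertex $u \in e$ is {\em exposed} if either $e$ has no sharp vertex, or there is a jump $i \ne j$ with $N_e(i) \ge K^{-4}$ for which $x^i_u$ lies outside the interval spanned by the values of $x^i$ on the sharp vertices. Note that a sharp vertex is never exposed. Let $\Ker(e,j)$ be the set of links $a$ of level at most $l$ such that $V_a$ lies in a part of $\cP_l$ containing an exposed vertex. This set does not depend on $x^j$, and
\begin{equation}\label{eq:kernel}
   \E\big[\,|\Ker(e,j)| \;\big|\; X\big] \le \Lambda_{e,j}^{O(1)} .
\end{equation}
To see this, fix $i$ and list the parts meeting $e$ in decreasing order of the maximum of $x^i$ on their intersection with $e$. A part containing a vertex whose value exceeds all the sharp values comes before the first marked part. The expected number of such parts is at most $K^{26}$. The same bound applies to values below all the sharp ones, and to the parts counted when there is no sharp vertex. There are at most $K^{12}$ choices of $i$, so (H2) gives \eqref{eq:kernel}.

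\paragraph{Weights}
The weight that $(e,j)$ places on a link $a$ is
\[
   \omega_a(e,j) := Q_e(j)\Big(\one\{a \in \Wit(e,j)\} + \Lambda_{e,j}^{18}\,\one\{a \in \Ker(e,j)\}\Big).
\]
With everything else fixed, this is homogeneous of degree two in $x^j$. Let
\[
   \lambda_a := \int \E \sum_{e \in F} \omega_a(e,j)\,d\mu_\sigma(x),
\]
where $j$ is a jump added to $X$ with vector $x$ and an independent uniform name. With the convention $0/0=0$, define
\[
   \rho_a(x)^2 := |x|_a^2 + \frac{1}{\lambda_a}\sum_{e :\, a \in \Wit(e,x)} Q_e(x), \qquad
   R_a(j)^2 := |x^j|_a^2 + \frac{1}{\lambda_a}\sum_{e \in F} \omega_a(e,j).
\]
Then $|x^j|_a \le \rho_a(j) \le R_a(j)$ and $\int \rho_a^2\,d\mu_\sigma \lesssim L_a^2$.

An {\em item} is a pair $(e,j)$ with $N_e(j) \ge 1$. Its {\em reach} $\kappa(e,j)$ is the least $k \ge 2$ such that
\begin{equation}\label{eq:reach}
   N_e(j) \le k^{10}, \quad\text{or some } a \in \Wit(e,j) \text{ has } L_a \le k \text{ and } k^{-4} \le \rho_a(j) \le k^8 .
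\end{equation}
Given $\sigma$, the reach depends only on $e$ and $x^j$. It will be a lower bound for the length of any name prefix stored for $j$ on the links of $\Wit(e,j)$.

\begin{lemma}\label{lem:moments}
For every link $a$, every $s>0$, and every $k \ge 2$:
\begin{enumerate}[label=(\roman*)]
\item $\sum_{b} \lambda_b/L_b \lesssim |F|$, where the sum is over all links;
\item $\E\,\#\{j : R_a(j) \ge s\} \lesssim L_a^2 s^{-2}$;
\item the items of reach at most $k$ have expected total $\omega_a$-weight $O(\lambda_a \log^2 k)$;
\item $\E \sum_{\text{items}} Q_e(j)\,\Lambda_e^{20}/\kappa(e,j) \lesssim |F|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $\sum_{b \in \Wit(e,j)} L_b^{-1} \lesssim 1$, the bound \eqref{eq:kernel}, and the moment bounds for $\Lambda_{e,j}$. For (ii), apply \eqref{eq:mecke}, and then \eqref{eq:tail} with the name, the marks, and the other jumps fixed.

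For fixed $e$ and $x$, \eqref{eq:path} and \eqref{eq:reach} show that only $O(\log^2 k)$ of the dilates $2^t x$ give an item of reach at most $k$. Also $4^{-t}Q_e(2^t x)=Q_e(x)$. Now \eqref{eq:mecke} gives (iii). Since $\Lambda_e=\Lambda_{e,j}$ for an item, the same argument bounds the expected sum of $Q_e(j)\Lambda_e^{20}$ over items of reach at most $k$ by $O(|F|\log^2 k)$. Summing over dyadic ranges of the reach gives (iv).
\end{proof}

\paragraph{Depths}
Say that $j$ is {\em $k$-heavy} at $a$ if $R_a(j) > 2^{-k/10}$. The {\em depth} $D_a$ is the least integer with the following properties. It is at least $\max(k_0,L_a)$. It is at least $L_l$ whenever $l \ge l(a)$ and $V_a$ lies in a marked part of $\cP_l$. Finally, for every $k \ge D_a$:
\begin{enumerate}[label=(D\arabic*)]
\item At most $k^{12}$ jumps have $\rho_a(j) \ge k^{-4}$.
\item Each $k$-class contains at most one $k$-heavy jump.
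\item In each $k$-class, the items $(e,j)$ for which $j$ is not $k$-heavy and $\kappa(e,j) \le 2k$ have total $\omega_a$-weight at most $2^{-k/20}\lambda_a$.
\end{enumerate}

\begin{lemma}\label{lem:depth}
It holds that $\E D_a^{25} \lesssim L_a^{25}$.
\end{lemma}

\begin{proof}
The marks contribute at most $\sum_l L_l^{25}L_l^{-26} \lesssim 1$. It remains to show that each of (D1)--(D3) fails at a given $k \ge \max(k_0,L_a)$ with probability $2^{-\Omega(k)}$. For (D1) this holds because the count is Poisson with mean $O(k^{10})$.

Let $\lambda_a z_j$ be the weight of those items of $j$ that are counted in (D3), so that $z_j \le 2^{-k/5}$. By Lemma~\ref{lem:moments}(ii),(iii) and Markov's inequality, except with probability $2^{-\Omega(k)}$ there are at most $2^{0.3k}$ jumps that are $k$-heavy, and $\sum_j z_j \le 2^{k/50}$. None of these quantities depends on the second strings of the names. Condition on everything other than those strings. Two given jumps now share a $k$-class with probability at most $2^{-k}$, so (D2) fails with probability at most $2^{-0.4k}$. Moreover,
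\[
   \E \sum_{k\text{-classes } C} \Big(\sum_{j \in C} z_j\Big)^2 \le \sum_j z_j^2 + 2^{-k}\Big(\sum_j z_j\Big)^2 \le 2 \cdot 2^{-0.18k}.
\]
If (D3) fails, the sum over classes exceeds $2^{-0.1k}$. Markov's inequality completes the proof.
\end{proof}

\paragraph{Records}
For every link $a$, the sketch $W$ stores $D_a$ and a set of {\em records}, one for each jump $j$ with $\rho_a(j) \ge D_a^{-4}$. We say that $j$ {\em owns} this record. It consists of
\begin{itemize}
\item its {\em length} $k := \max(D_a,\lceil \rho_a(j)^{1/8}\rceil)$;
\item the $k$-class of $j$;
\item a point within $k^{-4}$ of $c_a x^j$, taken from a fixed net of $\{c_a x : |x|_a \le k^8\}$.
\end{itemize}
By (H4), a record takes $O(k^{13})$ bits. By (D1), the data at $a$ has a prefix-free encoding of length
\[
   O\Big(D_a^{25} + \sum_{j :\, \rho_a(j) \ge 1} \rho_a(j)^{13/8}\Big).
\]
This has expectation $O(L_a^{25})$ by Lemma~\ref{lem:depth} and \eqref{eq:tail}. Summing with (H1) gives
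\begin{equation}\label{eq:entropy}
   \Ent(W) \lesssim d .
\end{equation}

A record {\em fits} a jump if the name of the jump lies in the class stored in the record. Two properties follow from (D2) and \eqref{eq:reach}, respectively.
\begin{enumerate}[label=(R\arabic*)]
\item The records at $a$ lie in distinct $D_a$-classes. In particular, at most one of them fits any given jump.
\item If $(e,j)$ is an item and $a \in \Wit(e,j)$, then a record owned by $j$ at $a$ has length at least $\kappa(e,j)$.
\end{enumerate}

\subsection{Interference at a link}

Fix two samples with the same sketch, and use primes for the second. The depths are common to both. We regard $X$ and $X'$ as disjoint sets, so each record has two owners, one in each. For $y \in X \cup X'$, the value $\rho_a(y)$ is computed in the sample containing $y$. Everything up to the proof of Lemma~\ref{lem:sketch} is deterministic, and holds also with the samples interchanged.

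Let $(e,j)$ be an item of $X$ with reach $\kappa$. The following quantities measure the increments at a link $a$ that could be confused with that of $j$.
\begin{itemize}
\item Put $I_a(e,j) := k^8$ if some record at $a$, of length $k$, fits $j$, is not owned by $j$, and has an owner $y \sim_\kappa j$. Otherwise put $I_a(e,j) := 0$.
\item Let $J_a(e,j)$ be the largest value of $\rho_a(y)$ over the jumps $y \in X \cup X'$ that have no record at $a$ and satisfy $y \sim_\kappa j$, or $0$ if there are none. By (D1) the maximum exists, and it is less than $D_a^{-4}$.
\end{itemize}

\begin{lemma}\label{lem:link}
For every link $a$,
\begin{equation}\label{eq:link}
   \sum_{\text{items}} \omega_a(e,j)\, I_a(e,j)^2 \lesssim \frac{\lambda_a}{D_a^2}, \qquad
   \sum_{\substack{\text{items with } a \in \Wit(e,j)\\ \text{and } J_a(e,j) > \kappa(e,j)^{-4}}} Q_e(j)\, J_a(e,j)^{3/2} \lesssim \frac{\lambda_a}{D_a^2}.
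\end{equation}
\end{lemma}

\begin{proof}
We first show the following.
\begin{enumerate}[label=($*$)]
\item For any $y \in X \cup X'$ and $k \ge D_a$, the items $(e,j)$ for which $j$ is not $k$-heavy and $j \sim_{\max(k,\kappa(e,j))} y$ have total $\omega_a$-weight $O(2^{-k/20}\lambda_a)$.
\end{enumerate}
For such an item, choose $t \ge 0$ with $2^t k \le \max(k,\kappa(e,j)) \le 2^{t+1}k$. If $j$ is not $2^t k$-heavy, then the item is counted by (D3) for the $2^t k$-class of $y$. Otherwise there is $r \in \{1,\ldots,t\}$ such that $j$ is $2^r k$-heavy but not $2^{r-1}k$-heavy. By (D2), for each $r$ only one jump in the $2^r k$-class of $y$ has this property, and all its items together weigh at most $\lambda_a R_a(j)^2 \le 2^{-2^{r-1}k/5}\lambda_a$. Summing over $t$ and $r$ proves ($*$).

Consider the first sum. If a record of length $k$ fits $j$ and is not owned by $j$, then its owner in $X$ is a $k$-heavy jump in the $k$-class of $j$. Hence $j$ is not $k$-heavy. Applying ($*$) to both owners, we see that this record contributes $O(k^{16}2^{-k/20}\lambda_a)$. There are at most $D_a^{12}$ records, all of length at least $D_a$, and the first bound follows.

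For an item in the second sum, choose $y$ attaining $J_a(e,j)$ and put $k := \lceil \rho_a(y)^{-1/4}\rceil$. Then $D_a \le k \le \kappa(e,j)$. By (D1), at most $2k^{12}$ jumps $y$ give any one value of $k$. So by ($*$), the items for which $j$ is not $k$-heavy contribute $O(\lambda_a\sum_{k \ge D_a} k^{12}2^{-k/20})$, which is small enough.

In the remaining items $j$ is $k$-heavy, so $y$ determines $j$ by (D2). Furthermore, $j$ has no record at $a$. Indeed, by (R2) such a record would have length at least $k$. Then $y$ and the owner of that record in the sample of $y$ would be two $k$-heavy jumps in one $k$-class. Among the jumps $y$ chosen for the remaining items of $j$, let $y_j$ maximize $\rho_a$. The map $j \mapsto y_j$ is injective, and these items contribute at most
\[
   \lambda_a\,\rho_a(j)^2\rho_a(y_j)^{3/2} \le \lambda_a\big(\rho_a(j)^{7/2}+\rho_a(y_j)^{7/2}\big).
\]
Finally, by (D1) the sum of $\rho_a^{7/2}$ over all jumps without a record at $a$ is $O(\sum_{t \ge 0}(2^t D_a)^{12-14}) = O(D_a^{-2})$.
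\end{proof}

For an item $(e,j)$ define
\[
   \Err(e,j) := \sum_{a \in \Wit(e,j)} \Big(I_a(e,j) + J_a(e,j)^{3/4}\,\one\{J_a(e,j) > \kappa(e,j)^{-4}\}\Big).
\]
Cauchy--Schwarz with the weights $L_a$, followed by Lemmas~\ref{lem:link} and \ref{lem:moments}(i), gives
\begin{equation}\label{eq:err}
   \sum_{\text{items}} Q_e(j)\Err(e,j)^2 \lesssim \sum_a \frac{L_a\lambda_a}{D_a^2} \lesssim |F| .
\end{equation}

\subsection{Matching the jumps}

The two samples may group the records into jumps in different ways. We compare them by viewing a record as an edge between its two owners and summing over a connected component. Such a component may be large, but it uses few name prefixes.

Call $S \subseteq X \cup X'$ {\em thin} if it meets at most $8\log^2 k$ of the $k$-classes, for every $k \ge 2$. Suppose that $S$ is thin, and that either $R=\rho_a$ and $s \le D_a^{-4}$, or $R=N_e$ and $s \le \Lambda_e^{-4}$. Then
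\begin{equation}\label{eq:thin}
   \sum_{i \in S \cap X :\ R(i) \le s} R(i) \lesssim s^{3/4}.
\end{equation}
Indeed, for $0<t \le s$ the jumps with $R(i) \ge t$ lie in distinct $\lceil t^{-1/4}\rceil$-classes, by (D2) or (S). So $S \cap X$ contains $O(\log^2(1/t))$ of them, and we integrate over $t$.

\begin{lemma}\label{lem:component}
Let $u,v \in e \in F$, and let $\cB$ be a set of records at links of $\cA(u,v)$, viewed as the edges of a bipartite multigraph on $X \cup X'$. Let $S$ be a union of at most two connected components, all of whose edges have length at least $k \ge 2$. Then $S$ is thin, and
\[
   \Big|\sum_{i \in S \cap X} x^i(u,v) - \sum_{y \in S \cap X'} x^y(u,v)\Big| \lesssim k^{-2} + \sum_{a \in \cA(u,v)} \sum_{i \in S_a} \rho_a(i),
\]
where $S_a$ consists of the jumps in $S$ that own no record of $\cB$ at $a$.
\end{lemma}

\begin{proof}
Let $P(r)$ be the number of $r$-classes that $S$ meets. Only an edge of length less than $r$ can join two different $r$-classes. By (R1), $S$ has at most $P(D_a)$ edges at the link $a$, and they have length at least $D_a$. Therefore
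\[
   P(r) \le 2 + \sum_{a \in \cA(u,v) :\ D_a<r} P(D_a).
\]
By induction in order of depth, $P(r) \le 2^{1+t}$, where $t$ is the number of terms in this sum. By \eqref{eq:path}, $P(r) \le 8\log^2 r$.

Now expand the difference using (H3). The two ends of an edge at $a$ have the same net point, so their terms cancel up to $O(\max(k,D_a)^{-4})$. There are $O(\log^2 D_a)$ such edges, and by \eqref{eq:path} these errors total $O(k^{-2})$. Each $i \in S_a$ contributes at most $2\rho_a(i)$.
\end{proof}

Fix $e \in F$, and write $\Lambda := \Lambda_e$, $\Lambda' := \Lambda'_e$, and $M := \max(\Lambda,\Lambda')$. Call a vertex $v$ {\em $k$-deep} if $D_a \ge k$ for every link with $v \in V_a$.

\begin{lemma}\label{lem:match}
Let $k \ge M$, and let $j \in X$ satisfy $N_e(j) \ge k^{-4}$. By {\rm (S)}, at most one $j' \in X'$ satisfies $j' \sim_k j$ and $N_e(j') \ge k^{-4}$; interpret $N_e(j')$ as $0$ if there is none. Then for all $u,v \in e$,
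\[
   |x^j(u,v)| \le N_e(j') + O(k^9).
\]
If $u$ and $v$ are $k$-deep, the error term improves to $O(k^{-2})$. The implied constants do not depend on $k_0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:component} to the records of length at least $k$, taking $S$ to be the component of $j$. Then $S$ lies in one $k$-class. Its members other than $j$ and $j'$ have $N_e<k^{-4}$, so by \eqref{eq:thin} their terms on the left total $O(k^{-3})$.

On the right, the jumps with no record at $a$ contribute $O(D_a^{-3})$, again by \eqref{eq:thin}. A record of length less than $k$ with an owner in $S$ fits $j$. There is at most one such record at each link, it occurs only when $D_a<k$, and it contributes at most $2k^8$. Summing with \eqref{eq:path} proves both claims.
\end{proof}

Call $j \in X$ {\em large} if $N_e(j) \ge M^{10}$. Apply Lemma~\ref{lem:match} to its witness pair with $k_j := \lceil N_e(j)^{1/10}\rceil$. Since $k_0$ is large, we obtain a {\em partner} $j' \in X'$ with
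\begin{equation}\label{eq:partner}
   j' \sim_{k_j} j, \qquad N_e(j') \ge N_e(j)/2 .
\end{equation}
Distinct large jumps lie in distinct $M$-classes, so they have distinct partners. Applying the lemma with $k=M$ selects the same $j'$ and gives
\begin{equation}\label{eq:crude}
   \delta_j := \big(N_e(j)-N_e(j')\big)_+ \lesssim M^9 .
\end{equation}
This is not yet enough. The error in $Y_e$ is about $N_e(j)\delta_j$, and each dyadic scale can contribute a constant to the second moment of $N_e(j)$. The next lemma gives a bound that can be summed over the scales.

\begin{lemma}\label{lem:fine}
If $j$ is large and $\delta_j>0$, then at least one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $\delta_j \lesssim \Err(e,j) + \Lambda^{10}/\kappa(e,j)$.
\item $M=\Lambda'$, and $I'_a(e,j') \ge 1$ for some $a \in \Ker'(e,j')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa := \kappa(e,j)$, $k := \max(\kappa,\Lambda)$, and $K := \max(k,\Lambda')$. By \eqref{eq:reach} and $N_e(j') \le N_e(j)$, both $K$ and $\kappa'(e,j')$ are at most $k_j$. Hence
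\begin{equation}\label{eq:close}
   j \sim_K j' \qquad\text{and}\qquad j \sim_{\kappa'(e,j')} j' .
\end{equation}
Let $(u,v)$ be the witness pair of $(e,x^j)$, and let $z := x^j-x^{j'}$. Then $\delta_j \le z(u,v)$.

\paragraph{A bound for one pair}
Suppose that each of $p,q \in e$ either belongs to $\{u,v\}$ or is $K$-deep. Then every link of $\cA(p,q)$ outside $\Wit(e,j)$ has depth at least $K$. Let $\cB$ consist of all records at links of $\cA(p,q)$, except for
\begin{enumerate}[label=(\arabic*)]
\item those that are owned by $j$ and have length less than $k$;
\item those that fit $j$, are not owned by $j$, and have length less than $K$.
\end{enumerate}
Let $S$ be the union of the components of $j$ and $j'$. A record of length less than $k$ with an owner in the $k$-class of $j$ fits $j$, and so has been excluded. Thus $S$ lies in this class, and all of its edges have length at least $k$.

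We estimate the right-hand side in Lemma~\ref{lem:component}. All excluded records are at links of $\Wit(e,j)$. By (R2), those of type (1) occur only if $\kappa<k=\Lambda$, and then by \eqref{eq:path} they contribute $O(\Lambda^9) \le O(\Lambda^{10}/\kappa)$. A record of type (2) at $a$ contributes at most $2I_a(e,j)$. By \eqref{eq:thin}, the jumps with no record at $a$ contribute $O(J_a(e,j)^{3/4})$. Either this term appears in $\Err(e,j)$, or $J_a(e,j) \le \max(\kappa,D_a)^{-4}$. The terms of the second kind total $O(\kappa^{-2})$.

On the left-hand side, every $i \ne j$ in $S \cap X$ has $N_e(i)<k^{-4}$ by (S), so these jumps contribute $O(k^{-3})$. Also, the jumps of $S \cap X'$ with $N_e<K^{-4}$ contribute $O(K^{-3})$. We conclude that
\begin{equation}\label{eq:pair}
   |z(p,q)| \lesssim \Err(e,j) + \frac{\Lambda^{10}}{\kappa} + \sum_{y \in S^*} |x^y(p,q)|,
\end{equation}
where $S^* := \{y \in S \cap X' : y \ne j',\ N_e(y) \ge K^{-4}\}$.

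If $S$ lies in one $K$-class, then $S^*$ is empty by (S). In particular, if $K=k$, then (a) follows by taking $(p,q)=(u,v)$. So assume that $K=\Lambda'>k$, in which case $M=\Lambda'$, and assume that (b) fails. From now on, sharp and exposed vertices are those of $(e,j')$ in the second sample. Since $\Lambda'_{e,j'}=K$, the definition of depth shows that sharp vertices are $K$-deep.

\paragraph{Case 1: each of $p,q$ is exposed or sharp}
We claim that $S$ lies in the $K$-class of $j$. Consider an edge of length less than $K$ with an end in this class. It fits $j$ and is not of type (2), so it is owned by $j$. Its link $a$ has $L_a \le D_a<K$. Thus $V_a$ contains no sharp vertex, so it contains an exposed one, and $a \in \Ker'(e,j')$. By \eqref{eq:close}, the record fits $j'$, and if it were not owned by $j'$ we would have $I'_a(e,j') \ge 1$. So the edge joins $j$ to $j'$. This proves the claim, and hence $S^*=\emptyset$.

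\paragraph{Case 2: neither $p$ nor $q$ is exposed}
For each $y \in S^*$ there are sharp vertices $p_y,q_y$ with $|x^y(p,q)| \le |x^y(p_y,q_y)|$. Lemma~\ref{lem:match}, with the samples interchanged, bounds this by $N_e(i_y)+O(K^{-2})$. Here $i_y \in X$ satisfies $i_y \sim_K y$, and the first term is absent if the lemma provides no such jump.

The jumps in $S^* \cup \{j'\}$ lie in distinct $K$-classes. So the $i_y$ are distinct from each other and from $j$. They form a thin set, because they lie in distinct $K$-classes that $S$ meets. They also lie in the $k$-class of $j$, so $N_e(i_y)<k^{-4}$. Now \eqref{eq:thin} gives
\[
   \sum_{y \in S^*} |x^y(p,q)| \lesssim k^{-3} + K^{-2}\log^2 K \lesssim 1/\kappa .
\]

\smallskip
If $u$ and $v$ are both exposed, use Case 1 for $(u,v)$. Otherwise $e$ has a sharp vertex $q$, and each of $(u,q)$ and $(v,q)$ falls under one of the two cases. Since $z(u,v)=z(u,q)-z(v,q)$, the bound \eqref{eq:pair} gives (a).
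\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sketch}]
The entropy bound is \eqref{eq:entropy}. By symmetry it remains to bound $\E\sum_e (Y_e-Y'_e)_+^2$.

Fix $e$, and let $B_e$ be the second largest value of $N_e$ on $X$, counted with multiplicity (or $0$ if there is none). By \eqref{eq:tail}, $\Pr(B_e \ge s) \lesssim s^{-4}$. At most $M^{12}$ jumps contribute to $Y_e$. Each one that is not large contributes at most $M^{20}$. The contribution of a large jump $j$ exceeds that of its partner by at most $2N_e(j)\delta_j$. Let $j$ maximize $N_e$, and use \eqref{eq:crude} for all the other large jumps. This gives
\[
   (Y_e-Y'_e)_+ \lesssim M^{32} + M^{21}B_e + N_e(j)\,\delta_j ,
\]
where the last term is omitted if there is no large jump. The first two terms have bounded second moments, by H\"older's inequality, the bound $\E B_e^3 \lesssim 1$, and the moment bounds for $\Lambda_e$ and $\Lambda'_e$.

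We are left with the sum of $Q_e(j)\delta_j^2$ over $e$. The hyperedges for which Lemma~\ref{lem:fine}(a) holds contribute $O(|F|)$ in expectation, by \eqref{eq:err} and Lemma~\ref{lem:moments}(iv). If (b) holds, then \eqref{eq:partner} and \eqref{eq:crude} give, for some link $a$,
\[
   Q_e(j)\,\delta_j^2 \lesssim Q_e(j')\,(\Lambda'_e)^{18} \le \omega'_a(e,j')\,I'_a(e,j')^2 .
\]
These terms total $O(|F|)$ by Lemmas~\ref{lem:link} and \ref{lem:moments}(i), applied to the second sample.
\end{proof}

\section{Hypergraph sparsification}

We first deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:flat}. We then prove Theorem~\ref{thm:flat} by constructing hierarchies.

\subsection{Partial coloring}

As in \cite{ES18}, we find a partial coloring by maximizing a linear function over a convex body. The use of the Sauer--Shelah lemma below is in the spirit of \cite{Elton83}.

\begin{lemma}\label{lem:coloring}
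Let $m := |E|$ and $\eta := C\sqrt{n/m}$, where $C$ is a large absolute constant. There is $s \in [-1,1]^E$ with at least $m/400$ coordinates equal to $-1$ such that
\begin{equation}\label{eq:coloring}
   \Big|\sum_{e \in E} s_e w_e Q_e(x)\Big| \le \eta\, Q_H(x) \qquad \text{for all } x \in \R^V .
\end{equation}
\end{lemma}

\begin{proof}
Let $f(x) := (w_e Q_e(x))_{e \in E}$ and $B := \conv\{\pm f(x) : Q_H(x)=1\}$. This set is compact, since $\sqrt{Q_H}$ is a seminorm and $f$ is invariant under translation by its kernel. The vectors satisfying \eqref{eq:coloring} form the scaled polar $\eta B^\circ$. For $\sigma \in \{-1,1\}^E$, let $s^\sigma$ maximize $\langle\sigma,s\rangle$ over $\eta B^\circ \cap [-1,1]^E$. If some $s^\sigma$ has at least $m/200$ coordinates in $\{-1,1\}$, then $s^\sigma$ or $-s^\sigma$ is the required vector. Suppose that this never happens.

Both convex sets contain a neighborhood of $0$, so the normal cone of their intersection is the sum of their normal cones \cite[Cor.~23.8.1]{Rockafellar70}. Hence $\sigma=z+z'$, where $z$ is normal to $\eta B^\circ$ and $z'$ is normal to the cube at $s^\sigma$. We have $\langle z,s^\sigma\rangle \le \langle\sigma,s^\sigma\rangle \le m$, so the bipolar theorem gives $z \in (m/\eta)B$. Thus there are finitely supported nonnegative measures $\mu^\pm$ with
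\[
   z = \int f\,d\mu^+ - \int f\,d\mu^-, \qquad \int Q_H\,d(\mu^++\mu^-) \le m/\eta .
\]
Let $G_\sigma$ be the set of $e$ with $|s^\sigma_e|<1$ and $\int w_e Q_e\,d(\mu^++\mu^-) \le 200/\eta$. It omits at most $m/100$ hyperedges, and $z_e=\sigma_e$ for $e \in G_\sigma$.

There are at most $2^{0.09m}$ possibilities for $G_\sigma$. So one set $G$ arises from at least $2^{0.91m}$ sign vectors, and these have at least $2^{0.9m}$ distinct restrictions to $G$. Since $\sum_{i \le m/4}\binom mi \le 2^{0.82m}$, the Sauer--Shelah lemma gives a set $G' \subseteq G$ with $|G'|>m/4$ on which they realize every sign pattern.

After multiplying the measures by $\eta/200$, we have for every $\tau \in \{-1,1\}^{G'}$ two measures $\mu^\pm_\tau$ that are flat for $(V,G',w)$ and satisfy
\[
   \int w_e Q_e\,d\mu^+_\tau - \int w_e Q_e\,d\mu^-_\tau = \frac{\eta\,\tau_e}{200} \qquad (e \in G').
\]
Applying Theorem~\ref{thm:flat} to both assignments gives $\eta|G'| \lesssim \sqrt{n|G'|}$. This is a contradiction when $C$ is large.
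\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
While more than $C'n/\e^2$ hyperedges remain, apply Lemma~\ref{lem:coloring}, replace $w_e$ by $(1+s_e)w_e$, and delete the hyperedges of weight zero. A round that starts with $m_t$ hyperedges changes each energy by a factor in $[1-\eta_t,1+\eta_t]$, where $\eta_t=C\sqrt{n/m_t}$. Since $m_{t+1} \le (1-1/400)m_t$, we have $\sum_t \eta_t \lesssim \e/\sqrt{C'}$. For large $C'$ this sum is at most $\e/2$, and the product of the factors lies in $[1-\e,1+\e]$.
\end{proof}

\subsection{Splitting by length}

Give each pair $\{u,v\}$ that lies in a hyperedge the length $\ell(u,v) := \min\{w_e^{-1/2} : u,v \in e\}$. Let $T$ be a minimum spanning forest for these lengths, and write $\ell(\cdot)$ also for the total length of a subforest. Let $T(e)$ be the smallest subtree of $T$ containing $e$, and put
\[
   \ell_e := \min\big(w_e^{-1/2},\ \ell(T(e))\big).
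\]
By minimality of $T$, every edge of $T(e)$ has length at most $w_e^{-1/2}$, and hence at most $\ell_e$. Moreover $N_e(x) \le \sum_{\{u,v\} \in T(e)} |x(u,v)|$. So for every flat $\mu$,
\begin{equation}\label{eq:lengths}
   \|x(u,v)\|_{L^2(\mu)} \le \ell(u,v), \qquad \|N_e\|_{L^2(\mu)} \le \ell_e .
\end{equation}

For $t \in \Z$, let $E_t := \{e : 2^{t-1}<\ell_e \le 2^t\}$. Let $T_t$ consist of the edges of $T$ of length at most $2^t$, and put $d_t := 2^{-t}\ell(T_t)$. Each edge of $T$ contributes a geometric series to $\sum_t d_t$, so
\begin{equation}\label{eq:sizes}
   \sum_t d_t \le 2n .
\end{equation}
Every $e \in E_t$ lies in a component of $T_t$ whose total length exceeds $2^{t-1}$.

\begin{lemma}\label{lem:hierarchy}
If $E_t \ne \emptyset$, there are a set $F_t \subseteq E_t$ with $|F_t| \ge |E_t|/2$ and a hierarchy of size $d_t$ for $F_t$, such that the image of every flat measure under $x \mapsto 2^{-t}x$ is admissible.
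\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Take $E^* := \bigcup_t F_t$. For $e \in F_t$ we have $w_e Q_e(x) = 4^t w_e\, Q_e(2^{-t}x)$ and $4^t w_e \le 4$. By Theorem~\ref{thm:corr}, the sum to be bounded is $O(\sum_t \sqrt{d_t|F_t|})$. This is $O(\sqrt{n|E|})$ by \eqref{eq:sizes} and Cauchy--Schwarz.
\end{proof}

\subsection{Constructing the hierarchy}\label{sec:hierarchy}

\begin{proof}[Proof of Lemma~\ref{lem:hierarchy}]
By rescaling the weights we may assume that $t=0$. Put $m := |E_0|$. We measure diameters in the distance $\sup_\mu \|x(u,v)\|_{L^2(\mu)}$, where the supremum is over flat measures. By \eqref{eq:lengths}, each $e \in E_0$ satisfies $\int Q_e\,d\mu \le 1$, and so has diameter at most one. Every part $P$ that we construct is given an arbitrary center $o(P) \in P$.

\paragraph{Level zero}
Take a component of $T_0$ of total length greater than $1/2$, and a closed walk that traverses each of its edges twice. Parametrize the walk by arc length, cut it into as few intervals of length at most one as possible, and assign each vertex to one interval in which it is visited. Doing this for all such components produces a partition $\cP_0$ with $O(d_0)$ parts.

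A vector $x$ defines a function $g_x$ along the walk by linear interpolation. For a part $P$ with interval $I$, create a link $a$ with
\[
   V_a := P, \qquad (c_a x)_v := x_v-x_{o(P)}, \qquad |x|_a^2 := \int_I (g_x')^2 .
\]
Cauchy--Schwarz gives $\|c_a x\|_\infty \le |x|_a$, and \eqref{eq:lengths} gives $\int |x|_a^2\,d\mu \le 1$ for flat $\mu$. In particular, $P$ has diameter at most one.

Property (H4) is a weak form of the entropy estimate of \cite{BS67}, and has a short proof. If $|x|_a \le 1$, then $g_x-x_{o(P)}$ has total variation at most one on $I$, and changes by at most $\eta$ over any interval of length $\eta^2$. Scan a grid of mesh $\eta^2$, and note a point whenever the function has moved by more than $\eta$ since the last noted point. There are $O(1/\eta)$ noted points. Their positions, together with their values rounded to multiples of $\eta$, determine the function to within $O(\eta)$.

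\paragraph{Higher levels}
In step $l \ge 1$ we delete some hyperedges of $E_0$ and form $\cP_l$. Call a part of $\cP_l$ {\em active} if some hyperedge surviving step $l$ meets both the part and its complement, and let $n_l$ be the number of active parts. (All of $E_0$ survives step $0$.) Inactive parts, and their centers, are never changed again.

Step $l$ uses ball growing \cite{Awerbuch85,LR99}. Put $b_l := 4L_l^{52}$ and $\theta := 2^{-l-2}$, and choose an integer $r_l=O(4^l)$ with $(1+\theta)^{r_l} \ge b_l$. Regard the active parts of $\cP_{l-1}$ as nodes, with two nodes adjacent if a surviving hyperedge meets both. For a set $B$ of nodes, let
\[
   \vol(B) := \frac{|B|}{n_{l-1}} + \frac{\#\{\text{surviving hyperedges contained in } \bigcup B\}}{m}.
\]
The volumes of disjoint sets sum to at most $2$.

Write $B(\xi,r)$ for the ball of radius $r$ about a node $\xi$ in the current graph. As long as there are $\xi$ and $r<r_l$ with $\vol(B(\xi,r+1)) \le (1+\theta)\vol(B(\xi,r))$, remove $B(\xi,r)$ from the graph as a {\em cluster}, and delete the hyperedges that meet both it and its complement. These hyperedges lie in $B(\xi,r+1)$, so there are at most $\theta m \vol(B(\xi,r))$ of them. Step $l$ therefore deletes at most $2^{-l-1}m$ hyperedges.

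When this stops, every remaining ball of radius $r_l$ has volume at least $b_l/n_{l-1}$. A maximal disjoint family of such balls has at most $2n_{l-1}/b_l$ members. We can thus divide the remaining nodes into that many further clusters, each within distance $2r_l$ of one node.

Split every cluster into groups of $b_l$ nodes and at most one smaller group. Merge each group into a part of $\cP_l$. A removed cluster with at most $b_l$ nodes becomes inactive, and one with $s>b_l$ nodes yields at most $2s/b_l$ parts. Any other cluster with $s$ nodes yields at most $s/b_l+1$ parts. Hence
\begin{equation}\label{eq:decay}
   n_l \le 4n_{l-1}/b_l \le n_0 L_{l+1}^{-26}.
\end{equation}
For each active $P \in \cP_{l-1}$, contained in $P^+ \in \cP_l$, create a link $a$ of level $l$ with
\[
   V_a := P, \qquad (c_a x)_v := x_{o(P)}-x_{o(P^+)}, \qquad |x|_a := \|c_a x\|_\infty .
\]

\paragraph{Verification}
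Let $F_0$ be the set of hyperedges that are never deleted, so $|F_0| \ge m/2$. Property (H1) follows from \eqref{eq:decay}. A part of $\cP_l$ is a union of at most $b_1 \cdots b_l = L_l^{O(1)}$ parts of $\cP_0$, which gives (H2). Eventually no part is active, and then each $e \in F_0$ lies in a single part. Telescoping along the centers gives (H3). For links of positive level, (H4) holds because the image of $c_a$ has dimension at most one.

Finally, the largest diameter $\Delta_l$ of a part of $\cP_l$ satisfies $\Delta_l \le (4r_l+1)(\Delta_{l-1}+1)$. Thus $\Delta_l \le 2^{O(l^2)} \lesssim L_l$, and every flat measure is admissible.
\end{proof}

This completes the proofs of Theorems~\ref{thm:flat} and \ref{thm:main}.

\subsection{General sums of squared seminorms}\label{sec:norms}

The hierarchy relies on the fact that $Q_e$ is built from differences of coordinates. If arbitrary linear functionals are allowed, the analog of Theorem~\ref{thm:main} is false.

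\begin{proposition}
For infinitely many $n$, there are seminorms $N_1,\ldots,N_m$ on $\R^n$, each a maximum of absolute values of linear functionals, such that every $c \in \R_+^m$ with
\[
   \tfrac12\sum_i N_i^2 \le \sum_i c_i N_i^2 \le \tfrac32\sum_i N_i^2
\]
has $\Omega(n\log n)$ nonzero coordinates.
\end{proposition}

\begin{proof}
Let $p>10$ be prime and let $\zeta$ be a primitive $p$th root of unity. By the evaluation of Gauss sums, the $p^2$ unit vectors $p^{-1/2}(\zeta^{\alpha r^2+\beta r})_{r \in \Z/p}$, for $\alpha,\beta \in \Z/p$, have pairwise inner products of modulus at most $p^{-1/2}$. View them as vectors in $\R^n$ with $n=2p$.

Let $k := \lfloor\log p\rfloor$, and divide $m := k\lfloor p/10\rfloor$ indices into blocks of size $k$. Assign a different one of these vectors, $v_S$, to every nonempty subset $S$ of a block. Put $N_i(x) := \max_{S \ni i}|\langle v_S,x\rangle|$. Then $N_i(v_S)^2$ equals $1$ if $i \in S$ and is at most $1/p$ otherwise.

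Testing the upper bound at the vector of a whole block shows that the block has total $c$-weight at most $\frac32(k+m/p) \le 2k$. Hence $\sum_i c_i \le 2m$. If at least half of the $c_i$ vanish, then some block has a subset $S$ of size at least $k/2$ on which $c$ vanishes. But then
\[
   \sum_i c_i N_i(v_S)^2 \le \frac{2m}{p} \le \frac k5 < \frac12\sum_i N_i(v_S)^2,
\]
a contradiction.
\end{proof}

\begin{thebibliography}{ACK{$^+$}16}

\bibitem[ACK{$^+$}16]{ACKQWZ16}
A.~Andoni, J.~Chen, R.~Krauthgamer, B.~Qin, D.~P. Woodruff, and Q.~Zhang.
On sketching quadratic forms. In {\em ITCS}, 2016.

\bibitem[ANTV02]{ANTV02}
A.~Ambainis, A.~Nayak, A.~Ta-Shma, and U.~Vazirani.
Dense quantum coding and quantum finite automata. {\em J. ACM}, 49, 2002.

\bibitem[Awe85]{Awerbuch85}
B.~Awerbuch. Complexity of network synchronization. {\em J. ACM}, 32, 1985.

\bibitem[BKMT26]{BKMT26}
A.~Basu, P.~K. Kothari, R.~Meka, and S.~Tudose.
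Optimal sparsifiers for abelian Cayley graphs. arXiv:2607.08261, 2026.

\bibitem[BS67]{BS67}
M.~Sh. Birman and M.~Z. Solomyak.
Piecewise-polynomial approximations of functions of the classes $W_p^\alpha$. {\em Mat. Sb.}, 73, 1967.

\bibitem[BSS12]{BSS12}
J.~Batson, D.~A. Spielman, and N.~Srivastava.
Twice-Ramanujan sparsifiers. {\em SIAM J. Comput.}, 41(6):1704--1721, 2012.

\bibitem[BST19]{BST19}
N.~Bansal, O.~Svensson, and L.~Trevisan.
New notions and constructions of sparsification for graphs and hypergraphs. In {\em FOCS}, 2019.

\bibitem[CKN20]{CKN20}
Y.~Chen, S.~Khanna, and A.~Nagda.
Near-linear size hypergraph cut sparsifiers. In {\em FOCS}, 2020.

\bibitem[Elt83]{Elton83}
J.~Elton. Sign-embeddings of $\ell_1^n$. {\em Trans. Amer. Math. Soc.}, 279, 1983.

\bibitem[ES18]{ES18}
R.~Eldan and M.~Singh.
Efficient algorithms for discrepancy minimization in convex sets. {\em Random Structures Algorithms}, 53, 2018.

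\bibitem[JLS23]{JLS23}
A.~Jambulapati, Y.~P. Liu, and A.~Sidford.
Chaining, group leverage score overestimates, and fast spectral hypergraph sparsification. In {\em STOC}, pages 196--206, 2023.

\bibitem[KKTY21a]{KKTY21a}
M.~Kapralov, R.~Krauthgamer, J.~Tardos, and Y.~Yoshida.
Towards tight bounds for spectral sparsification of hypergraphs. In {\em STOC}, 2021.

\bibitem[KKTY21b]{KKTY21b}
M.~Kapralov, R.~Krauthgamer, J.~Tardos, and Y.~Yoshida.
Spectral hypergraph sparsifiers of nearly linear size. In {\em FOCS}, 2021.

\bibitem[KPS24]{KPS24}
S.~Khanna, A.~Putterman, and M.~Sudan.
Almost-tight bounds on preserving cuts in classes of submodular hypergraphs. In {\em ICALP}, 2024.

\bibitem[Lee23]{Lee23}
J.~R. Lee. Spectral hypergraph sparsification via chaining. In {\em STOC}, pages 207--218, 2023.

\bibitem[LP17]{LP17}
G.~Last and M.~Penrose. {\em Lectures on the Poisson Process}. Cambridge University Press, 2017.

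\bibitem[LR99]{LR99}
T.~Leighton and S.~Rao.
Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. {\em J. ACM}, 46, 1999.

\bibitem[LZ26]{LZ26}
C.~Liu and Y.~Zhang.
Rank-independent spectral hypergraph sparsification via global-dictionary chaining. arXiv:2607.09074, 2026.

\bibitem[Roc70]{Rockafellar70}
R.~T. Rockafellar. {\em Convex Analysis}. Princeton University Press, 1970.

\bibitem[RR20]{RR20}
V.~Reis and T.~Rothvoss.
Linear size sparsifier and the geometry of the operator norm ball. In {\em SODA}, 2020.

\bibitem[RR26]{RR26}
V.~Reis and T.~Rothvoss. Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147, 2026.

\bibitem[ST11]{ST11}
D.~A. Spielman and S.-H. Teng.
Spectral sparsification of graphs. {\em SIAM J. Comput.}, 40(4):981--1025, 2011.

\bibitem[SY19]{SY19}
T.~Soma and Y.~Yoshida. Spectral sparsification of hypergraphs. In {\em SODA}, 2019.

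\end{thebibliography}

\end{document}
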